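\documentclass[a4paper,10pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\title{On Coalitions for Functions with Minimal Influences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Inf}{\mathrm{Inf}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\osc}{\mathrm{osc}}
\newcommand{\cube}{\{-1,1\}^n}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a roughly balanced monotone Boolean function of $n$ variables whose influences are all $O(\log n/n)$, the least order allowed by the theorem of Kahn, Kalai and Linial. Friedgut conjectured that $f$ can be made almost constant by fixing $O(\log n)$ variables. We disprove this with a cyclically symmetric function on which no set of $e^{c\sqrt{\log n}}$ variables has influence more than $e^{-\sqrt{\log n}}$. We also prove a matching lower bound: for $(\log n)^{22}\leq M\leq e^{c\sqrt{\log n}}$, the influence that can be guaranteed to the best set of $M$ variables of such a function is $n^{-\Theta(1/\log M)}$.
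\end{abstract}

\section{Introduction}

If a voting rule gives each voter as little power as possible, must it hand the outcome to some very small group of voters? To make the question precise we view a voting rule as a function $f:\cube\to\{0,1\}$, and we measure power in the way proposed by Ben-Or and Linial \cite{bl}. The cube carries the uniform measure unless we say otherwise, and $\log$ is the natural logarithm.

\begin{definition}
The \emph{influence} $\Inf_R(f)$ of a set $R\subseteq[n]$ is the probability that $f$ is not determined by a random assignment to the variables outside $R$. The influence of the variable $i$ is $\Inf_{\{i\}}(f)$, and the \emph{total influence} $I(f)$ is the sum of the influences of the $n$ variables.
\end{definition}

Fixing the variables of $R$ changes the mean of $f$ by at most $\Inf_R(f)$.

Kahn, Kalai and Linial \cite{kkl} proved that some variable has influence $\Omega(\Var(f)\log n/n)$. This is attained by the \emph{tribes} function of \cite{bl}. Here the variables are split into tribes of size about $\log_2 n$, and $f=1$ when all the variables of some tribe equal $1$. When its mean is about $1/2$, each variable has influence $(1+o(1))\log n/n$, and yet a single tribe can dictate the outcome. In 2004 Friedgut conjectured that all functions attaining the bound share this weakness. We give the conjecture in the form recorded by Kahn and Kalai \cite{kk}.

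\begin{conjecture}[{Friedgut \cite[Conjecture 2.6]{friedgut}}]
\label{conjecture}
For all $K,\delta>0$ there is a constant $C$ with the following property. Let $f$ be monotone, with $1/3\leq\E f\leq2/3$, and let each variable have influence at most $K\log n/n$. Then there is a set $R$ of size at most $C\log n$ such that
$$\E[f\mid x_i=1\mbox{ for }i\in R]\geq1-\delta\quad\mbox{or}\quad\E[f\mid x_i=-1\mbox{ for }i\in R]\leq\delta .$$
\end{conjecture}

This should not be confused with the conjecture on coalitions in $[0,1]^n$ from the same paper, which was recently proved by Chattopadhyay and Gurumukhani \cite{cg}.

The general theory says little about small coalitions for these functions. It follows from \cite{kkl} that $O(n/\log n)$ variables suffice in place of $C\log n$. In terms of $s=I(f)/\Var(f)$, the argument of \cite{kkl} gives one variable of influence $e^{-O(s)}$ (see \cite{odonnell}), and Friedgut's junta theorem \cite{junta} gives a controlling set of size $e^{O(s)}$. When $s$ has order $\log n$, both bounds are powers of $n$. In the other direction, Ajtai and Linial \cite{al} built balanced functions on which every set of $o(n/\log^2n)$ variables has influence $o(1)$, but their bound on individual influences has order $\log^2n/n$. O'Donnell and Wimmer \cite{ow} and Rossman, Servedio and Tan \cite{rst} refuted other conjectures about functions of total influence $O(\log n)$, concerning approximation by small circuits.

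Our first result is that Conjecture \ref{conjecture} is false for every $K>1$, that is, even when the influences are almost exactly those of tribes.

\begin{theorem}
\label{example}
Let $0<\epsilon\leq1$, let $c=\epsilon/64$ and let $\log n\leq M\leq e^{c\sqrt{\log n}}$. If $n$ is large enough then there is a monotone function $f:\cube\to\{0,1\}$, invariant under cyclic shifts and with $\E f=1/2+o(1)$, such that each variable has influence at most $(1+\epsilon)\log n/n$ and
$$\Inf_R(f)\leq n^{-c/\log M}\quad\mbox{whenever }|R|\leq M .$$
\end{theorem}

For the largest value of $M$ the bound is $e^{-\sqrt{\log n}}$. Our second result, which takes up most of the paper, shows how much of the conjecture survives. It applies to all Boolean functions.

\begin{theorem}
\label{maintheorem}
There is an absolute constant $C$ with the following property. Let $f:\cube\to\{0,1\}$ be non-constant and let $s=I(f)/\Var(f)$. For every integer $k\geq2$ there is a set $R\subseteq[n]$ with
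$$|R|\leq C^ks^{21}\quad\mbox{and}\quad\Inf_R(f)\geq s^{-2}e^{-C(1+s/k)} .$$
\end{theorem}

The two theorems match up to the constant in the exponent.

\begin{corollary}
\label{sharp}
Fix $K\geq2$ and let $(\log n)^{22}\leq M\leq e^{\sqrt{\log n}/64}$. Then
$$\min_f\max_{|R|\leq M}\Inf_R(f)=n^{-\Theta(1/\log M)},$$
where $f$ ranges over the functions satisfying the hypotheses of Conjecture \ref{conjecture}.
\end{corollary}

A variant of the construction also answers a related question of Kahn and Kalai about expectation thresholds (see Section 6).

\section{Gated tribes}

A tribe is powerful because it can win on its own. We shall make it depend on a second event, which is unlikely and which a small coalition can do little to bring about.

\begin{definition}
A \emph{gated tribe} with parameters $(w,\ell,m)$ consists of a set of $w$ variables, called the \emph{tribe}, and $m$ sets of $\ell$ variables, called the \emph{clauses}, all pairwise disjoint. Their union is its \emph{support}. It is \emph{satisfied} if every variable of the tribe equals $1$ and every clause contains a variable equal to $1$.
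\end{definition}

Conjunctions of many clauses were used to resist coalitions by Ajtai and Linial \cite{al} and by Bourgain, Kahn and Kalai \cite{bkk}. Keeping the total influence logarithmic by working on $n^{o(1)}$ variables is a device from \cite{rst}. In our function the clauses provide the resistance, while the tribes make each gated tribe rare enough for us to use $n$ of them.

Let $\epsilon$, $c$ and $M$ be as in Theorem \ref{example} and let $n$ be large. Put
$$\ell=\lceil\log_2M\rceil,\qquad L=\frac{\epsilon\log n}{4\ell},\qquad w=\lfloor\log_2(ne^{-L})\rfloor .$$
As $\ell\leq2\log M$ and $\log^2M\leq c^2\log n$, we have
\begin{equation}
\label{Lbound}
\frac L8\geq\frac{c\log n}{\log M}\geq\sqrt{\log n}\geq\log M .
\end{equation}
Let $m$ be the least integer for which $p=2^{-w}(1-2^{-\ell})^m$ is at most $(\log2)/n$. Thus $p$ is the probability that a gated tribe with parameters $(w,\ell,m)$ is satisfied. Since $\ell\to\infty$ we have $np\to\log2$, and so
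\begin{equation}
\label{gate}
e^{-L}/4\leq(1-2^{-\ell})^m\leq e^{-L}.
\end{equation}
It follows that $2M\leq2^{\ell-1}L\leq m\leq2^\ell(L+2)$. In particular the support has size $u=w+\ell m=n^{o(1)}$.

Index the variables by $\Z_n$. Choose greedily a set $S$ of $u$ integers in $[1,2u^3]$ whose non-zero differences are all distinct. As $4u^3<n$, they remain distinct modulo $n$. Hence two distinct translates of $S$ share at most one point, and two distinct points lie in at most one translate. Fix a gated tribe with parameters $(w,\ell,m)$ and support $S$, and let $N(x)$ be the number of its $n$ translates which are satisfied by $x$. We define
$$f(x)=1\quad\mbox{if and only if}\quad N(x)\geq1 .$$
This function is monotone and invariant under cyclic shifts.

\begin{lemma}
\label{poisson}
We have $\PP(N=0)\to1/2$ and $\PP(N=1)\to(\log2)/2$.
\end{lemma}

\begin{proof}
Fix $r$ and consider $r$ distinct translates. If their supports are disjoint then all are satisfied with probability $p^r$. In general, set to $1$ the variables lying in two or more of the supports. This can only help, it makes the $r$ events independent, and it affects at most $r-1$ variables of each support. So the probability is at most $(2^{r-1}p)^r$. Only $O(u^2n^{r-1})=o(n^r)$ of the $r$-tuples have overlapping supports. Therefore the $r$th factorial moment of $N$ tends to $(\log2)^r$, and $N$ converges in distribution to a Poisson variable of mean $\log2$.
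\end{proof}

\begin{proof}[Proof of Theorem \ref{example}]
By Lemma \ref{poisson}, $\E f\to1/2$.

Next we bound the total influence. When $f(x)=1$, let $d(x)$ be the number of variables whose reversal makes $f$ zero, and otherwise let $d(x)=0$. Then $I(f)=2\E d$. Such a variable lies in the support of every satisfied translate, so $d\leq1$ when $N\geq2$. When $N=1$, it either belongs to the tribe of the satisfied translate or is the only variable equal to $1$ in one of its clauses. Given that a particular translate is satisfied, the expected number of variables of the second kind is $m\ell/(2^\ell-1)\leq2\ell(L+2)$. Hence
$$I(f)\leq2+2w\,\PP(N=1)+4np\,\ell(L+2)\leq\left(1+\frac{3\epsilon}4+o(1)\right)\log n .$$
By symmetry each variable has influence $I(f)/n$, as required.

Finally let $|R|\leq M$. If the variables outside $R$ do not determine $f$, then some translate whose support meets $R$ is satisfied once $R$ is set to $1$. At most $Mu$ translates meet $R$ in exactly one point, and each of them is then satisfied with probability at most $2p$. At most $M^2$ translates meet $R$ in two or more points. Each of these has at least $m-M\geq m/2$ clauses disjoint from $R$, so by (\ref{gate}) it is then satisfied with probability at most $e^{-L/2}$. Using (\ref{Lbound}) we obtain
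$$\Inf_R(f)\leq2Mup+M^2e^{-L/2}\leq n^{-1+o(1)}+e^{-L/4}\leq n^{-c/\log M}$$
for large $n$.
\end{proof}

\section{Marks}

We now begin the proof of Theorem \ref{maintheorem}. Its main step concerns a random point $X$ of the cube whose distribution changes slowly along the edges. We want a small set of coordinates outside which $X$ takes many values. The difficulty is that the law of $X$ may be a mixture of many pieces, each with its own small set, so that no coordinate stands out. We separate the pieces by revealing a little information about $X$ at a time.

Conditioning on random observations until a further one teaches us little is an idea of Montanari \cite{montanari} and of Raghavendra and Tan \cite{rt}. The observations we use are built from the squares of the successive biases of $X$. The logarithmic gain which they give in Section 4 is of the same kind as in the proof of the Kahn--Kalai--Linial theorem by Falik and Samorodnitsky \cite{fs}.

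In this section and the next, $X$ is a random point of $\cube$ with an arbitrary distribution, and $W$ is a random variable on the same space taking finitely many values. We write $X_{<j}$ for $(X_1,\ldots,X_{j-1})$, $X_{-j}$ for $X$ with its $j$th coordinate deleted, and $H$ for entropy.

\begin{definition}
\label{biases}
Given $W$, let
$$b_j=\E[X_j\mid X_{<j},W]\quad\mbox{and}\quad\beta_j=\E[X_j\mid X_{-j},W].$$
For $q\geq1$ we put $\En_q(W)=\sum_j\E|\beta_j|^q$, and we put $D(W)=n\log2-H(X\mid W)$. When $W$ is constant we write simply $\En_q$.
\end{definition}

As $b_j$ is a conditional expectation of $\beta_j$, we have $\sum_j\E|b_j|^q\leq\En_q(W)$. A random sign with mean $b$ has entropy at least $\log2-b^2$, so the chain rule gives
\begin{equation}
\label{deficit}
0\leq D(W)\leq\sum_j\E b_j^2\leq\En_2(W).
\end{equation}

\begin{definition}
Let $k\geq2$. Given $X$ and $W$, choose \emph{marks} $U_1,\ldots,U_n\in\{0,1\}$ independently, with $U_j=1$ with probability $b_j^2/k$. We call $W'=(W,U_1,\ldots,U_n)$ the \emph{marking} of $W$. The quantities of Definition \ref{biases} for $W'$ are denoted by $b_j'$ and $\beta_j'$.
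\end{definition}

We need to know that marking does not increase $\En_2$ or $\En_{3/2}$ by much. For two distributions $P,Q$ on a finite set, let $\Delta(P,Q)=\sum_z(\sqrt{P(z)}-\sqrt{Q(z)})^2$. The quantity $1-\Delta/2=\sum_z\sqrt{P(z)Q(z)}$ is multiplicative over product distributions, so $\Delta$ is subadditive over them. The next lemma records what Bayes' rule says about a single sign.

\begin{lemma}
\label{bayes}
Let a random sign have mean $a\in(-1,1)$, and let an observation have distribution $P^+$ or $P^-$ according to the sign. Let $a'$ be the conditional mean of the sign given the observation $z$, and let $\Delta=\Delta(P^+,P^-)$. Then
\begin{enumerate}
\item $|a'-a|\geq(1-a^2)|P^+(z)-P^-(z)|/2$,
\item $\E(a'-a)^2\leq(1-a^2)\Delta$, and
\item $\E\sqrt{1-a'^2}=\sqrt{1-a^2}\,(1-\Delta/2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The observation has distribution $P=\frac{1+a}2P^++\frac{1-a}2P^-$, and on its support
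$$a'-a=(1-a^2)\frac{P^+-P^-}{2P},\qquad1-a'^2=(1-a^2)\frac{P^+P^-}{P^2}.$$
The first and third statements follow at once. So does the second, because $(\sqrt{P^+}+\sqrt{P^-})^2\leq4P/(1-a^2)$ by the Cauchy--Schwarz inequality.
\end{proof}

We shall also use the following case of Burkholder's inequality.

\begin{proposition}[Burkholder \cite{burkholder}]
\label{burkholder}
If $Y_0,\ldots,Y_r$ is a real martingale then
$$\Big\|\Big(\sum_{j=1}^r(Y_j-Y_{j-1})^2\Big)^{1/2}\Big\|_{3/2}\leq2\|Y_r\|_{3/2}.$$
\end{proposition}

\begin{lemma}
\label{growth}
If $W'$ is the marking of $W$ then
$$\En_2(W')\leq(1+16/k)\,\En_2(W)\quad\mbox{and}\quad\En_{3/2}(W')\leq64\,\En_{3/2}(W).$$
\end{lemma}

\begin{proof}
We prove both inequalities term by term, so fix $i$. For $i\leq j\leq n$ let $\F_j$ be the $\sigma$-algebra generated by $W$ and the $X_l$ with $l\leq j$ and $l\neq i$. Then $Y_j=\E[X_i\mid\F_j]$ is a martingale with $Y_n=\beta_i$. For $j>i$ put
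$$b_j^\pm=\E[X_j\mid\F_{j-1},X_i=\pm1]\quad\mbox{and}\quad\delta_j=b_j^+-b_j^-$$
if $|Y_{j-1}|<1$, and $\delta_j=0$ otherwise. Note that $\delta_j$ is $\F_{j-1}$-measurable, and that the martingale stays constant once it reaches $\pm1$.

Condition on $\F_n$ and suppose that $|\beta_i|<1$. Given also $X_i=\pm1$, the marks are independent. The law of $U_j$ does not depend on $X_i$ for $j\leq i$, and has mean $(b_j^\pm)^2/k$ for $j>i$. As $k\geq2$, both $\sqrt{b^2/k}$ and $\sqrt{1-b^2/k}$ are $k^{-1/2}$-Lipschitz functions of $b\in[-1,1]$. So the two laws of $U_j$ have $\Delta\leq2\delta_j^2/k$, and the second part of Lemma \ref{bayes} gives
\begin{equation}
\label{variance}
\E[(\beta_i'-\beta_i)^2\mid\F_n]\leq\frac2k(1-\beta_i^2)\sum_{j>i}\delta_j^2 .
\end{equation}
This also holds when $|\beta_i|=1$, as both sides then vanish.

We now apply Lemma \ref{bayes} to the observation $X_j$, conditionally on $\F_{j-1}$. Here $|P^+(z)-P^-(z)|=|\delta_j|/2$ for both values of $z$. Since $\sum_z(\sqrt{P^+(z)}+\sqrt{P^-(z)})^2\leq4$, the Cauchy--Schwarz inequality gives $\Delta\geq\delta_j^2/4$. Writing $A_j=\sqrt{1-Y_j^2}$, we obtain
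\begin{equation}
\label{steps}
\E[A_j\mid\F_{j-1}]\leq A_{j-1}\Big(1-\frac{\delta_j^2}8\Big),\qquad|Y_j-Y_{j-1}|\geq(1-Y_{j-1}^2)\frac{|\delta_j|}4 .
\end{equation}
In particular $(A_j)$ is a supermartingale. As $1-\beta_i^2\leq A_n$, we have
$$\sum_{j>i}\E[(1-\beta_i^2)\delta_j^2]\leq\sum_{j>i}\E[A_{j-1}\delta_j^2]\leq8\,\E[A_i-A_n]\leq8\,\E[1-A_n]\leq8\,\E\beta_i^2 .$$
Since $\E[\beta_i'\mid\F_n]=\beta_i$, it follows from (\ref{variance}) that
$$\E\beta_i'^2=\E\beta_i^2+\E(\beta_i'-\beta_i)^2\leq(1+16/k)\,\E\beta_i^2 .$$

For the second inequality, let $\Omega\in\F_n$ be the event that $|Y_j|\leq1/2$ for all $j$. On $\Omega$ we have $|\delta_j|\leq\frac{16}3|Y_j-Y_{j-1}|$ by (\ref{steps}). So (\ref{variance}) and Jensen's inequality show that, on $\Omega$,
$$\E[|\beta_i'-\beta_i|^{3/2}\mid\F_n]\leq\Big(\frac{16}3\Big)^{3/2}\Big(\sum_{j>i}(Y_j-Y_{j-1})^2\Big)^{3/4}.$$
Proposition \ref{burkholder} then gives $\|(\beta_i'-\beta_i)1_\Omega\|_{3/2}\leq\frac{32}3\|\beta_i\|_{3/2}$. By Doob's maximal inequality $\PP(\Omega^c)\leq2^{3/2}\E|\beta_i|^{3/2}$, and since $|\beta_i'-\beta_i|\leq2$ this gives $\|(\beta_i'-\beta_i)1_{\Omega^c}\|_{3/2}\leq4\|\beta_i\|_{3/2}$. Altogether $\|\beta_i'\|_{3/2}\leq16\|\beta_i\|_{3/2}$, and $16^{3/2}=64$.
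\end{proof}

\section{Large traces}

For $B\subseteq\cube$ and $J\subseteq[n]$, let $\tr_J(B)$ be the proportion of points of the cube which agree outside $J$ with some point of $B$. In other words, it is the density of the trace of $B$ on $[n]\setminus J$. We first show that a marking which reveals little about $X$ points to a large trace.

\begin{lemma}
\label{cheap}
Suppose that $X$ takes its values in $B$. Let $W'$ be the marking of $W$, let $\gamma=D(W')-D(W)$ and let $\tau>0$. Then there is a random set $J\subseteq[n]$, determined by $W'$, such that
$$\E|J|\leq e^{k+1}\tau^{-2}\En_2(W)\quad\mbox{and}\quad\E\log\frac1{\tr_J(B)}\leq6\gamma+2\tau^{1/2}\En_{3/2}(W).$$
\end{lemma}

\begin{proof}
Let $a_j=\E[b_j^2\mid W,U_{<j}]$ and take
$$J=\{j:\,a_j>\tau^2e^{-k-1}\}.$$
As $\sum_j\E a_j\leq\En_2(W)$, the bound on $\E|J|$ is Markov's inequality.

The number $\gamma$ is the mutual information between $X$ and the marks, given $W$. We expand it by the chain rule in two ways. Write $\kappa(x,y)=x\log\frac xy+(1-x)\log\frac{1-x}{1-y}$. Revealing the marks one at a time gives
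$$\gamma=\sum_j\E\,\kappa\big(b_j^2/k,\;a_j/k\big).$$
Now $\kappa$ is non-negative, and also $\kappa(x,y)\geq x\log(x/y)-x$. If $j\notin J$ and $|b_j|>\tau$ then $\log(b_j^2/a_j)\geq k+1$, and so $\kappa(b_j^2/k,a_j/k)\geq b_j^2$. If $|b_j|\leq\tau$ then $b_j^2\leq\tau^{1/2}|b_j|^{3/2}$. Therefore
$$\E\sum_{j\notin J}b_j^2\leq\gamma+\tau^{1/2}\En_{3/2}(W).$$
Revealing instead the coordinates of $X$ one at a time, and using Pinsker's inequality $\kappa(x,y)\geq2(x-y)^2$, gives
$$\gamma=\sum_j\E\,\kappa\Big(\frac{1+b_j'}2,\frac{1+b_j}2\Big)\geq\frac12\sum_j\E(b_j'-b_j)^2 .$$
Since $b_j'^2\leq2b_j^2+2(b_j'-b_j)^2$, we conclude that
\begin{equation}
\label{light}
\E\sum_{j\notin J}b_j'^2\leq6\gamma+2\tau^{1/2}\En_{3/2}(W).
\end{equation}

Now condition on a value $\omega$ of $W'$, which fixes $J$. The restriction of $X$ to $[n]\setminus J$ takes at most $2^{n-|J|}\tr_J(B)$ values. As conditioning cannot increase entropy, the entropy of this restriction is at least
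$$\sum_{j\notin J}H(X_j\mid X_{<j},W'=\omega)\geq\sum_{j\notin J}\big(\log2-\E[b_j'^2\mid W'=\omega]\big).$$
Hence $\log(1/\tr_J(B))\leq\sum_{j\notin J}\E[b_j'^2\mid W'=\omega]$. Averaging over $\omega$ and using (\ref{light}) finishes the proof.
\end{proof}

By Lemma \ref{growth} we can afford to mark $k$ times, and one of these markings must reveal little. This gives the following theorem. It may be compared with the results of Keevash and Long \cite{kl} and of Keller and Lifshitz \cite{kli}, which describe small sets whose edge boundary is close to the isoperimetric minimum.

\begin{theorem}
\label{traces}
There is an absolute constant $C_0$ with the following property. Let $X$ be a random point of $B\subseteq\cube$ with $\En_2\leq\sigma$ and $\En_{3/2}\leq V$, where $\sigma,V\geq1$. For every integer $k\geq2$ there is a set $J\subseteq[n]$ with
$$|J|\leq C_0^k\sigma V^4\quad\mbox{and}\quad\tr_J(B)\geq e^{-C_0(1+\sigma/k)}.$$
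\end{theorem}

\begin{proof}
Let $W_0$ be constant and let $W_{r+1}$ be the marking of $W_r$. By Lemma \ref{growth}, for $r\leq k$ we have
$$\En_2(W_r)\leq e^{16}\sigma\quad\mbox{and}\quad\En_{3/2}(W_r)\leq64^kV .$$
By (\ref{deficit}), $D(W_k)-D(W_0)\leq e^{16}\sigma$. So there is some $r<k$ with $D(W_{r+1})-D(W_r)\leq e^{16}\sigma/k$. Apply Lemma \ref{cheap} to $W_r$ with $\tau=(64^kV)^{-2}$. The resulting set $J$ satisfies
$$\E|J|\leq e^{k+17}64^{4k}\sigma V^4\quad\mbox{and}\quad\E\log\frac1{\tr_J(B)}\leq\frac{6e^{16}\sigma}k+2 .$$
By Markov's inequality, with positive probability neither quantity exceeds three times the stated bound.
\end{proof}

\section{Proof of Theorem \ref{maintheorem}}

It is natural to apply Theorem \ref{traces} to the set of points at which a given variable is pivotal. However, the edge boundary of this set may be too large, so we smooth $f$ first. We use the standard notation of Fourier analysis on the cube, as in \cite{odonnell}. For a real function $F$, let $\partial_iF(x)$ be half the difference between the values of $F$ with $x_i$ set to $1$ and to $-1$. Let $T_\rho f(x)=\E f(y)$, where the $y_i$ are independent signs with means $\rho x_i$.

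\begin{lemma}
\label{smooth}
Let $f$ and $s$ be as in Theorem \ref{maintheorem}, let $\rho=s^{-1/s}$ and let $F=T_\rho f$. Then for some $i$ there is a random point $X$ of the set $\{x:|\partial_iF(x)|\geq s^{-2}\}$ with $\En_2\leq32s$ and $\En_{3/2}\leq s^5$.
\end{lemma}

\begin{proof}
Let $v=\Var(f)=\sum_{S\neq\emptyset}\hat f(S)^2$. We have $\sum_S|S|\hat f(S)^2=I(f)/4=sv/4$, so that $s\geq4$. Put
$$h_i=\partial_iF,\qquad g_i=\max\{|h_i|-s^{-2},0\},\qquad A=\sum_i\E h_i^2,\qquad G=\sum_i\E g_i^2 .$$
We begin with four estimates. Firstly, by Jensen's inequality,
$$A=\sum_S|S|\rho^{2|S|}\hat f(S)^2\geq\sum_{S\neq\emptyset}\rho^{2|S|}\hat f(S)^2\geq v\rho^{s/2}=v/\sqrt s .$$
Secondly, $h_i=\rho T_\rho\partial_if$, so $\sum_i\E|h_i|\leq sv/2$. As $g_i^2\geq h_i^2-2s^{-2}|h_i|$, this gives
\begin{equation}
\label{mass}
G\geq A-v/s\geq A/2\geq v/(2\sqrt s).
\end{equation}
Thirdly, $t\rho^{2t}$ is decreasing for $t\geq s$ and equals $1/s$ at $t=s$. Splitting the sum at $|S|=s$, we get
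\begin{equation}
\label{second}
\sum_{i,j}\E(\partial_jh_i)^2\leq\sum_S|S|^2\rho^{2|S|}\hat f(S)^2\leq sA+v/4\leq2sA\leq4sG .
\end{equation}
Fourthly, fix $x$ and let $y$ be as in the definition of $T_\rho f(x)$. The variables $(y_i-\rho x_i)/\sqrt{1-\rho^2}$ are orthonormal with mean zero, and the inner product of $f(y)$ with the $i$th of them is $\rho^{-1}\sqrt{1-\rho^2}\,h_i(x)$. Since $f(y)$ has variance at most $1/4$, Bessel's inequality gives $\sum_ih_i(x)^2\leq1/(4(\rho^{-2}-1))\leq s/8$. As $g_i\leq s^2h_i^2/4$, it follows that
\begin{equation}
\label{pointwise}
\sum_ig_i(x)\leq s^3/32\quad\mbox{for every }x .
\end{equation}

For each $i$ such that $g_i$ is not identically zero, consider the random point whose distribution is proportional to $g_i^2$, and write $\En_q^{(i)}$ for its value of $\En_q$. If $g_i$ takes the values $a$ and $b$, not both zero, at the ends of an edge in direction $j$, then $|\beta_j|=|a^2-b^2|/(a^2+b^2)$ on this edge. Thus
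$$\frac{a^2+b^2}2\beta_j^2\leq(a-b)^2\quad\mbox{and}\quad\frac{a^2+b^2}2|\beta_j|=(a+b)\frac{|a-b|}2 .$$
Average over the edges and use $|\partial_jg_i|\leq|\partial_jh_i|$. We find that
$$\E g_i^2\cdot\En_2^{(i)}\leq4\sum_j\E(\partial_jh_i)^2\quad\mbox{and}\quad\E g_i^2\cdot\En_1^{(i)}\leq2\sum_j\E[g_i|\partial_jh_i|].$$
Now $|\partial_jh_i|=|\partial_ih_j|$ is at most the average of $|h_j|$ over $x_i$, and $g_i$ does not depend on $x_i$. So $\E[g_i|\partial_jh_i|]\leq\E[g_i|h_j|]$. Summing over $i$ and using (\ref{mass}), (\ref{second}) and (\ref{pointwise}), we obtain
$$\sum_i\E g_i^2\cdot\En_2^{(i)}\leq16sG\quad\mbox{and}\quad\sum_i\E g_i^2\cdot\En_1^{(i)}\leq2\cdot\frac{s^3}{32}\cdot\frac{sv}2\leq\frac{s^5}2G .$$
Hence some $i$ has $\En_2^{(i)}/(32s)+\En_1^{(i)}/s^5\leq1$. This proves the lemma, since $\En_{3/2}^{(i)}\leq\En_1^{(i)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{maintheorem}]
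Take $F$ and $i$ from Lemma \ref{smooth} and let $B=\{x:|\partial_iF(x)|\geq s^{-2}\}$. By Theorem \ref{traces} there is a set $J$ with
$$|J|\leq32\,C_0^ks^{21}\quad\mbox{and}\quad\tr_J(B)\geq e^{-C_0(1+32s/k)}.$$
Let $R=J\cup\{i\}$. Write $\osc_RF(x)$ for the largest value of $F(x')-F(x'')$ over points $x',x''$ agreeing with $x$ outside $R$, and define $\osc_Rf$ likewise, so that $\Inf_R(f)=\E\,\osc_Rf$. Applying the same noise to $x'$ and $x''$ outside $R$ shows that $\osc_RF\leq T_\rho(\osc_Rf)$. On the other hand, $\osc_RF(x)\geq2s^{-2}$ whenever $x$ agrees outside $J$ with a point of $B$. Therefore
$$\Inf_R(f)\geq\E\,\osc_RF\geq2s^{-2}\tr_J(B),$$
and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sharp}]
The upper bound is Theorem \ref{example} with $\epsilon=1$. For the lower bound, any $f$ under consideration has $s\leq5K\log n$, so $s^{21}=O(M^{21/22})$. We may assume that $C\geq2$ in Theorem \ref{maintheorem}, and we apply it with $k=\lfloor\log M/(23\log C)\rfloor$. For large $n$ we have $k\geq2$ and $|R|\leq M$, while
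$$\log\frac1{\Inf_R(f)}\leq2\log s+C+\frac{Cs}k=O\Big(\frac{\log n}{\log M}\Big),$$
because $\log n/\log M\geq\sqrt{\log n}$.
\end{proof}

\section{Concluding remarks}

Kahn and Kalai \cite{kk} recorded Conjecture \ref{conjecture} next to a question of their own. Let $\F$ be an increasing family of subsets of $[n]$, let $\mu_p$ be the product measure of density $p$, and define $p_c$ by $\mu_{p_c}(\F)=1/2$. The \emph{expectation threshold} $q(\F)$ is the supremum of those $q$ for which there is a family $\G$ with $\sum_{A\in\G}q^{|A|}<1/2$ such that every member of $\F$ contains a member of $\G$. Park and Pham \cite{pp} proved that $p_c=O(q(\F)\log n)$. Suppose that this is tight and that $p_c$ is bounded away from $0$ and $1$. The question is whether some set $R$ of size $O(\log n)$ must then satisfy $\mu_{p_c}(S\in\F\mid S\cap R=\emptyset)<1/2-\Omega(1)$. Gated tribes show that the answer is no.

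\begin{proposition}
For infinitely many $n$ there is an increasing family $\F$ with $1/2<p_c<3/5$ and $q(\F)=O(1/\log n)$ such that $\mu_{p_c}(S\in\F\mid S\cap R=\emptyset)\geq1/2-o(1)$ whenever $|R|\leq n^{1/7}$.
\end{proposition}

\begin{proof}
Let $\ell$ be large, and take $8^\ell$ gated tribes with parameters $(\ell,\ell,\ell2^\ell)$ whose supports partition $[n]$. Then $n\leq2\ell^216^\ell$, so $n^{1/7}\leq(3/2)^\ell$. Let $S\in\F$ if no gated tribe is satisfied by the point whose coordinates are $-1$ on $S$ and $1$ elsewhere.

A set formed by choosing one random variable from each tribe lies in $\F$, and it contains a given set $A$ with probability at most $\ell^{-|A|}$. So $\sum_{A\in\G}\ell^{-|A|}\geq1$ whenever every member of $\F$ contains a member of $\G$, and $q(\F)\leq1/\ell$.

Under $\mu_{1/2}$ a gated tribe is satisfied with probability $(1+o(1))(2e)^{-\ell}$, and under $\mu_{3/5}$ with probability at most $\exp(-\ell(6/5)^\ell)$. As $2e<8$, we have $1/2<p_c<3/5$. Under $\mu_{p_c}$ a gated tribe is satisfied with probability at most $8^{-\ell}$, so the probability that all its clauses contain a $1$ is at most $8^{-\ell}(5/2)^\ell=(5/16)^\ell$. A set $R$ of size at most $(3/2)^\ell$ meets at most $|R|$ supports, and fewer than half of the clauses in each. Setting its variables to $1$ therefore lowers the probability of $\F$ by at most $(3/2)^\ell(5/16)^{\ell/2}=o(1)$.
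\end{proof}

We leave two quantitative questions open. The first is the correct form of Corollary \ref{sharp} for $M$ below $(\log n)^{22}$; we have made no attempt to optimize this exponent. The second is the size of the smallest set which achieves the full conclusion of Conjecture \ref{conjecture}, that is, which almost forces the outcome. Theorem \ref{example} shows that $e^{c\sqrt{\log n}}$ variables may not be enough. Theorem \ref{maintheorem} shows that $e^{O(\sqrt{\log n})}$ variables always attain influence $e^{-O(\sqrt{\log n})}$, but we have not shown that such sets can be combined into one of constant influence.

\end{document}
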